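# Adjusting randomized experiments with arbitrary prediction algorithms: valid inference and the optimal variance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine what can be guaranteed when a randomized experiment is adjusted with a prediction algorithm about which nothing is assumed. In the Neyman–Rubin model, we turn any algorithm into a confidence interval for the average treatment effect, using polynomially many calls to it. The interval is asymptotically valid whenever the outcomes have bounded fourth moments and neither arm is negligibly small. There is no condition on the covariates, and the algorithm need not be consistent, convergent or stable. If $R(t)$ bounds the algorithm's prediction error when it is trained on a fraction $t$ of the individuals, the interval corresponds, up to an arbitrarily small error, to a variance of at most $1/\inf\int_0^1P$. The infimum is over polynomials $P\ge 1/R$ with nonnegative coefficients. This guarantee is optimal, including the constant: for every such curve $R$, no estimator or valid interval can guarantee less. For learning curves with diminishing returns, the optimal variance is exactly $R(1/2)$.

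**Keywords.** Randomized experiment, Neyman–Rubin model, covariate adjustment, cross-fitting, learning curve, minimax optimality

## 1. Introduction

The conclusions of a randomized experiment can rest on the randomization alone [2]. Adjusting for many covariates can sharpen them, but it brings in assumptions that the design does not supply. Bloniarz, Liu, Zhang, Sekhon and Yu [1] justified Lasso adjustment under sparsity, a cone invertibility condition, and the scaling $s\log p/\sqrt n\to0$. Their analysis of a catheter trial shows the difficulty. The conditions could not be checked, the scaling quantity was estimated at $3.55$, and the method they recommended, a cross-validated Lasso followed by least squares, lay outside their theory.

Later work has weakened these assumptions considerably (Section 6). Design-based results that adjust the whole sample at no first-order cost still require the fitted predictions to converge, to be stable, or to have a special algebraic form. Two questions remain. Can an investigator use any algorithm and still rely on the randomization alone? And if all that is known about the algorithm is how well it predicts, how much precision can be obtained from it?

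We answer both. Let $R(t)$ bound the out-of-sample error of the algorithm when it is trained on a fraction $t$ of the individuals, and define

$$
\mathcal V(R)=\Big[\inf\Big\{\int_0^1P(t)\,dt:\ P \text{ a polynomial with nonnegative coefficients},\ P\ge 1/R\text{ on }[0,1]\Big\}\Big]^{-1}. \tag{1}
$$

We construct a Wald interval that is valid for every algorithm (Theorem 1). Without knowing $R$, it attains the variance $\mathcal V(R)$ up to an arbitrarily small error (Theorem 2). No procedure can guarantee a smaller variance or a shorter interval (Theorem 3).

The construction has two parts. First, the algorithm is run on many subsamples, and its outputs serve as covariates in ridge regressions, which are averaged over a long logarithmic range of penalties. This stabilizes any algorithm with no asymptotic loss of accuracy. Second, estimates from different training fractions are combined by a convex program, whose dual leads to (1).

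## 2. Framework and definitions

Individual $i=1,\dots,n$ has fixed potential outcomes $a_i$ under treatment and $b_i$ under control, and fixed covariates of any kind. A uniformly random set of $n_A$ individuals is treated. With $T_i$ the treatment indicator, we observe $Y_i=T_ia_i+(1-T_i)b_i$. The target is $ATE=\bar a-\bar b$, where bars denote population averages. Put $p_A=n_A/n$ and $p_B=1-p_A$.

**Definition 1.** An *algorithm* is a measurable map that returns predictions $\hat a,\hat b\in\mathbb R^n$. Its inputs are all the covariates, the records $(i,T_i,Y_i)$ of a training sample, a random seed, and a nominal sampling fraction $t$ that it is free to ignore.

**Definition 2.** For an individual $i$ and $t\in(0,1)$, draw a training sample in which each $j\ne i$ is, independently, treated with probability $tp_A$, a control with probability $tp_B$, and absent otherwise. The *learning curve* of the algorithm is

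$$
R_n(t)=\frac1n\sum_{i=1}^n E\Big[\frac{(a_i-\hat a_i)^2}{p_A}+\frac{(b_i-\hat b_i)^2}{p_B}\Big].
$$

For fixed linear predictions, this is the quantity targeted by the conservative variance estimate in Theorem 2 of [1]. For the constant predictions $\bar a,\bar b$ it is Neyman's bound for the difference in means, which we denote by $\sigma^2_{\rm unadj}$.

For $u,v\in\mathbb R^n$ we write $\langle u,v\rangle=n^{-1}\sum_iu_iv_i$, $\|u\|^2=\langle u,u\rangle$ and $u\otimes u=n^{-1}uu^T$. The Frobenius norm of a matrix is $\|\cdot\|_F$, so that $\|u\otimes u\|_F=\|u\|^2$.

## 3. Treatment effect estimation

Fix an integer $K\ge2$. For $l=1,\dots,K-1$, put $t_l=l/K$ and $t_l'=(1-1/K)t_l$.

**Step 0: thinning.** Let $\varepsilon=n^{-1/3}$ and $\theta=(1-1/K)/(1-\varepsilon)$. We take $n$ large enough that $\theta\le1-1/(2K)$. Draw a multinomial vector $(N_A,N_B,N_0)$ with $n$ trials and probabilities $((1-\varepsilon)p_A,(1-\varepsilon)p_B,\varepsilon)$. If $N_A\le n_A$, $N_B\le n-n_A$ and $N_0\le2\varepsilon n$, keep $N_A$ treated and $N_B$ control individuals chosen at random. Otherwise, which has exponentially small probability, report $\widehat{ATE}=0$ and $\hat\sigma=1$.

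In the remaining steps, vectors are indexed by the kept individuals and $n$ is their number. The values $p_A,p_B,\theta$ are unchanged. Put $\gamma=\sqrt{\log n}$, $\kappa=e^{-\gamma}$, $M=\gamma^{1/4}$ and

$$
\psi(x)=\frac1\gamma\int_\kappa^1\frac{x}{x+\lambda}\,\frac{d\lambda}{\lambda}\in[0,1],\qquad x\ge0 .
$$

**Step 1: one split at level $l$.**

(a) Place each individual independently in a pool $S$ with probability $t_l$. Divide the others between sets $H_1$ and $H_2$ by fair coins. Let $D$ be the diagonal matrix with entries $1\{i\notin S\}$.

(b) Draw $n$ independent subsamples of $S$, each retaining every member independently with probability $\theta$. Run the algorithm on each, with nominal fraction $t'_l$. Clip the outputs $\hat a$ to $[-M,M]$, obtaining $f_1,\dots,f_n\in\mathbb R^n$. Set

$$
\hat\Gamma=D\Big(\frac1n\sum_{h=1}^nf_h\otimes f_h+\mathbf 1\otimes\mathbf 1\Big)D,\qquad \check a_i=\frac{2\cdot1\{i\in H_1\}T_iY_i}{p_A},\qquad \tilde a=\psi(\hat\Gamma)\,\check a .
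$$

Thus $\tilde a$ is an average of ridge fits of $\check a$ on the algorithm's outputs and a constant. Define $\tilde b$ in the same way from $\hat b$, $1-T_i$ and $p_B$.

(c) Put $\omega_i=2\cdot1\{i\in H_2\}/(1-t_l)$ and $\delta_i=T_i(Y_i-\tilde a_i)/p_A-(1-T_i)(Y_i-\tilde b_i)/p_B$. Compute

$$
\frac1n\sum_i\omega_i(\tilde a_i-\tilde b_i+\delta_i)\qquad\text{and}\qquad\frac1n\sum_i\omega_i\delta_i^2 . \tag{2}
$$

**Step 2: averaging.** Let $\widehat{ATE}_l$ and $\hat V_l$ be the averages of the two quantities in (2) over $n$ independent splits.

**Step 3: combining the levels.** Let

$$
\mathcal N=\Big\{\nu\in[K^{-2},1]^{K-1}:\ \sum_l\nu_lt_l^k\le\frac1{k+1}\ \text{ for all }k=0,1,2,\dots\Big\}. \tag{3}
$$

This set contains $(1/K,\dots,1/K)$, and only finitely many of its constraints can bind. Let $\hat\sigma^2$ be the value, and $\hat w$ the optimal weights, of the convex program

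$$
\min\Big\{\sum_lw_l^2\Big(\frac{\hat V_l}{\nu_l}+\frac1K\Big):\ w_l\ge0,\ \sum_lw_l=1,\ \nu\in\mathcal N\Big\}. \tag{4}
$$

The estimator is $\widehat{ATE}=\sum_l\hat w_l\widehat{ATE}_l$. The confidence interval is $\widehat{ATE}\pm q_\alpha\hat\sigma/\sqrt n$, where $q_\alpha=\Phi^{-1}(1-\alpha/2)$.

## 4. Theoretical results

### 4.1 Conditions

**Condition 1.** There is a constant $p_0>0$ with $p_0\le p_A\le1-p_0$.

**Condition 2.** There is a constant $L$ with $n^{-1}\sum_ia_i^4\le L$ and $n^{-1}\sum_ib_i^4\le L$.

Limits are taken along arbitrary sequences of populations and algorithms, with $K,p_0,L$ fixed. The next theorem is therefore uniform over both.

### 4.2 Validity

**Theorem 1.** *Assume Conditions 1 and 2, and let the algorithm be arbitrary. There are random variables $\varsigma_n\in[0,1]$, independent of $Z\sim N(0,1)$, such that the bounded Lipschitz distance between the laws of $\sqrt n(\widehat{ATE}-ATE)/\hat\sigma$ and $\varsigma_nZ$ tends to zero. In particular,*

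$$
\liminf_{n\to\infty}\Pr\big(|\widehat{ATE}-ATE|\le q_\alpha\hat\sigma/\sqrt n\big)\ge1-\alpha .
$$

*Moreover, $nE(\widehat{ATE}-ATE)^2\le E\hat\sigma^2+o(1)$.*

**Remark 1.** The algorithm may be cv(Lasso) or cv(Lasso+OLS) from [1], on any design matrix of any dimension. It may equally be a random forest, a neural network or an automated specification search. The estimator differs from that of [1], so the theorem makes no claim about that estimator itself.

**Remark 2.** Ordinary cross-fitting does not have this property. Take $p_A=1/2$, $a=b=0$ and a balanced covariate $x_i=\pm1$. Let the algorithm return $\hat a_i=\hat b_i=x_i\,\mathrm{sign}\{\sum_j(2T_j-1)x_j\}$, where the sum is over its training sample. The absolute value of the two-fold cross-fitted $t$-statistic converges in law to $(|Z_1|+|Z_2|)/\sqrt2$, with $Z_1,Z_2$ independent standard normals. A nominal 95% interval then has limiting coverage $0.95^2$.

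## 5. Optimal length of the confidence interval

Call $R:[0,1]\to(0,\infty]$ a *reference curve* if $1/R$ is continuous and not identically zero.

**Theorem 2.** *Assume Conditions 1 and 2. Let $R$ be a reference curve with $\limsup_nR_n(t)\le R(t)$ for each $t\in(0,1)$. Then*

$$
\limsup_{n\to\infty}E\hat\sigma^2\le\mathcal V(R)+\epsilon_K,
$$

*where $\epsilon_K$ depends only on $R$ and $K$, and $\epsilon_K\to0$ as $K\to\infty$. Whatever the learning curve,*

$$
E\hat\sigma^2\le\frac{K}{K-1}\,\sigma^2_{\rm unadj}+\frac1K+o(1).
$$

**Corollary 1.** *The variance in Theorem 2 satisfies*

$$
\mathcal V(R)\le\min\Big\{R(1/2),\ \Big(\int_0^1\frac{dt}{R(t)}\Big)^{-1}\Big\}.
$$

*It equals the first term if $1/R$ is concave and nondecreasing. It equals the second if $1/R$ is a power series with nonnegative coefficients.*

If the prediction error converges to the same constant for every $t$, then $\mathcal V(R)$ is that constant. For large $K$, the interval is therefore essentially as short as those obtained by assuming convergence of the fit. The next result shows that the guarantee cannot be improved for any curve.

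**Theorem 3.** *Assume Condition 1. Let $R$ be a reference curve and let $0<v<\mathcal V(R)$. There are a constant $L$ and an algorithm with the following property. Let $\mathcal P_n$ be the set of populations that satisfy Condition 2 and on which the algorithm has $R_n(t)\le R(t)$ for all $t$. Then every estimator $\widetilde{ATE}$ satisfies*

$$
\liminf_{n\to\infty}\ \sup_{\mathcal P_n}\ nE(\widetilde{ATE}-ATE)^2\ge v .
$$

*Every interval $CI$ with $\liminf_n\inf_{\mathcal P_n}\Pr(ATE\in CI)\ge1-\alpha$ satisfies*

$$
\liminf_{n\to\infty}\ \sup_{\mathcal P_n}\ \sqrt n\,E|CI|\ge2q_\alpha\sqrt v .
$$

**Remark 3.** The competitors in Theorem 3 may be biased, may know the algorithm and $R$, and need be valid only on $\mathcal P_n$. The populations in the proof have constant treatment effects up to $2/n$. The bound is thus unrelated to the usual conservativeness of Neyman's variance.

**Remark 4.** Suppose $R(t)=\sigma^2(1+d/t)$, the shape associated with estimating about $dn$ parameters. Training on an independent replicate of the whole experiment corresponds to the variance $\sigma^2(1+d)$. By Corollary 1, $\mathcal V(R)=\sigma^2(1+2d)$. In the worst case, reusing the data exactly doubles the cost of learning.

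## 6. Related work

Lin [3] established design-based inference for least squares adjustment in fixed dimension, and [1] treated the Lasso. Lei and Ding [9] allowed a growing dimension. Lu, Yang and Wang [10] reached $p$ proportional to $n$ with a debiased linear adjustment that is quadratic in the assignments.

Cross-fitting [4, 5] and its design-based versions [6, 7] permit general algorithms, provided that the predictions approach a deterministic target. This remains the assumption in recent work such as [8]. For independent observations, Fava [11] proves a central limit theorem for cross-fitting without such a target, under stability and locality conditions on the algorithm. Rules that aggregate $p$-values over splits [29] need no such conditions, but they pay through a more conservative level.

The closest approach is sequential adjustment, in which each individual is adjusted by a fit to the preceding ones. Luedtke and van der Laan [12] use it for independent and identically distributed data, dividing each term by an estimated conditional standard deviation. Li and Zhao [13] give a design-based version for black-box predictions, assuming that the accumulated conditional variance concentrates. Uncorrelated terms with variances $R(t)$, even when optimally weighted, give the harmonic mean in Corollary 1. The value $\mathcal V(R)$ is never larger and can be smaller. In Remark 4 with $d=0.1$, the harmonic mean is $1.32\sigma^2$ and $\mathcal V(R)=1.2\sigma^2$. Lower bounds with known assignment probabilities appear in [26, 27], stated in terms of function classes. We know of no earlier characterization in terms of the learning curve.

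Several ingredients are borrowed. Leave-one-out and split-averaged adjustments appear in [14, 15], and regression on fitted predictions is stacking [18]. Bagging was used to obtain stability in [17], and [16] shows that it stabilizes any bounded algorithm against deletion of one observation. We need a stronger, operator-norm form of stability, which comes from the average over penalties. Step 0 is a variant of Hájek's coupling [19]. Lemma 2 uses the arguments behind the level-one inequality [21] and Friedgut's junta theorem [20]. Lemma 4 follows from [22, 23, 24] and is close to a theorem of De and Servedio [25]. The lower bound uses the additive form of secret sharing [28].

## 7. Discussion

Conditions on the algorithm are unnecessary for valid adjustment, and (1) is exactly the variance that predictive accuracy alone can guarantee.

The results have two limitations. First, they are asymptotic, and our error bounds decay only at logarithmic rates. We have not studied the procedure numerically, and a practical version would need better choices of $\gamma$ and $M$. Second, Theorem 3 concerns the worst algorithm with a given learning curve, and that algorithm is artificial. Knowledge of a particular algorithm's structure may permit a variance below $\mathcal V(R)$. Adapting to such structure while keeping Theorem 1 is a natural next problem.

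## Appendix A. Proofs of Theorems 1–3 and Corollary 1

Throughout, $C$ denotes constants depending only on $K,p_0,L$. We write $z_i=(T_i-p_A)/\sqrt{p_Ap_B}$ and $z_U=\prod_{i\in U}z_i$. We use two standard inequalities.

* **Efron–Stein.** If $g$ is a function of independent variables and $g_j$ does not depend on the $j$th, then $\operatorname{Var}g\le\sum_jE(g-g_j)^2$.
* **Hypercontractivity** [21, Chapter 10]. Consider a product of finite probability spaces in each of which every atom has mass at least $\mu$. Let $\mathsf T_\varrho$ be the tensor power of $g\mapsto Eg+\varrho(g-Eg)$. If $m>2$ and $0\le\varrho\le(m-1)^{-1/2}\mu^{1/2-1/m}$, then $\|\mathsf T_\varrho g\|_{L^m}\le\|g\|_{L^2}$. In particular, the $L^4$ and $L^2$ norms of polynomials of bounded degree are comparable.

### A.1 Reduction to independent assignments

Step 0 labels each individual as kept and treated, kept and control, or discarded. Given the three counts, the labelling is uniform by symmetry. By Hoeffding's inequality, its law is within $3\exp(-2p_0^2n^{1/3})$ in total variation of independent labels with probabilities $((1-\varepsilon)p_A,(1-\varepsilon)p_B,\varepsilon)$. Since $\|\tilde a\|\le\|\check a\|\le C$, and likewise for $\tilde b$, both $\widehat{ATE}$ and $\hat\sigma$ are bounded by $C$ whenever $N_0\le2\varepsilon n$. We may therefore use independent labels and restrict attention to that event.

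Condition on the kept set. The assignments in it are independent Bernoulli$(p_A)$, and it satisfies Condition 2 with $2L$. Averaged over kept sets, the squared difference between its average treatment effect and $ATE$ is at most $C\varepsilon/n$. It thus suffices to prove Theorem 1 for Steps 1–3, with independent assignments and any $\theta\in[1/2,1-1/(2K)]$. The errors will be uniform, so they can be averaged over the kept set.

We work in this setting in Sections A.2–A.3 and Appendix B.

### A.2 Proof of Theorem 1

Fix $l$ and write $t=t_l$. Record the pool as $X\in\{0,1,*\}^n$, with $X_i=T_i$ for $i\in S$ and $X_i=*$ otherwise. Let $f$ be the clipped output $\hat a$ on one subsample. Define idealized versions of the quantities in Step 1:

$$
\Sigma(X)=E[f\otimes f\mid X],\qquad\Gamma=D\{\Sigma(X)+\mathbf 1\otimes\mathbf 1\}D,\qquad Q_\lambda=(\Gamma+\lambda I)^{-1},
$$

$$
r=Da-\psi(\Gamma)Da=\frac1\gamma\int_\kappa^1Q_\lambda Da\,d\lambda . \tag{5}
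$$

The residual $r$ is a function of $X$ and vanishes on $S$. The following four lemmas are proved in Appendix B. The first two hold for both arms.

**Lemma 1 (accuracy).** *We have $\|r\|\le\|a\|$ and $\max_i|r_i|\le Cn^{1/4}$. For all real $\xi_0,\xi_1$,*

$$
\|r\|^2\le\big\|D\big(a-\xi_0\mathbf 1-\xi_1E[f\mid X]\big)\big\|^2+(\xi_0^2+\xi_1^2)/\gamma .
$$

**Lemma 2 (stability).** *There are a nonrandom set $J$ with $|J|\le C\gamma n^{1/8}$, and vectors $r^{(j)}$ depending only on $S$ and $(T_i)_{i\ne j}$, such that*

$$
E\sup_{\|u\|=1}\sum_{j\notin J}\langle u,r-r^{(j)}\rangle^2\to0,\qquad E\sum_{j\notin J}\|r-r^{(j)}\|^4\to0 . \tag{6}
$$

Enlarging $J$ preserves (6), so we use one $J$ for all levels and both arms. Let $\Lambda$ denote the sum over the two arms of the supremum in (6). With $r^a,r^b$ the residuals (5) for the two arms, put

$$
\rho=\sqrt{p_B/p_A}\;r^a+\sqrt{p_A/p_B}\;r^b,\qquad F_l=\frac{1}{(1-t)\sqrt n}\sum_{i\notin J}z_iE[\rho_i\mid T],
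$$

$$
V_l=\frac1{1-t}\,E\Big[\frac{\|r^a\|^2}{p_A}+\frac{\|r^b\|^2}{p_B}\ \Big|\ T_J\Big]\le C .
$$

By Cauchy–Schwarz, $\|\rho\|^2\le\|r^a\|^2/p_A+\|r^b\|^2/p_B$.

**Lemma 3.** *$\sqrt n(\widehat{ATE}_l-ATE)-F_l\to0$ in $L^2$, and $\hat V_l-V_l\to0$ in $L^1$.*

**Lemma 4.** *Fix $k_0$, and consider polynomials $G_n=\sum_{1\le|W|\le k_0}d_Wz_W$ with nonrandom coefficients and bounded variances. Suppose that $\max_i|d_{\{i\}}|\to0$. Suppose also that for all $k_1,k_2\ge1$ with $k_1+k_2\le k_0$, the operator norm of*

$$
\big(d_{U\cup U'}1\{U\cap U'=\emptyset\}\big)_{|U|=k_1,\,|U'|=k_2} \tag{7}
$$

*tends to zero. Then the bounded Lipschitz distance between the law of $G_n$ and $N(0,\operatorname{Var}G_n)$ tends to zero.*

Let $(w^*,\nu^*)$ solve (4) with $V_l$ in place of $\hat V_l$, and let $\sigma_*^2\ge K^{-2}$ be the value. These are functions of $T_J$. Put $F=\sum_lw_l^*F_l$. In parts (i) and (ii) we condition on $T_J$, and $E_S$ denotes the average over the pool.

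**(i) The variance of $F$.** For fixed $S$ and $i\notin J$, expand $\rho_i=\sum_{U\subset J^c}c_{i,U}(S)z_U$. The coefficient vanishes unless $i\notin S$ and $U\subset S$. That event is impossible if $i\in U$, and otherwise has probability $(1-t)t^{|U|}$. Hence

$$
(E_Sc_{i,U})^2\le(1-t)t^{|U|}E_Sc_{i,U}^2 .
$$

The coefficient of $z_W$ in $F_l$ is $(1-t)^{-1}n^{-1/2}\sum_{i\in W}E_Sc_{i,W\setminus i}$. By Cauchy–Schwarz over $i\in W$, the part of $F_l$ of degree $k+1$ has variance at most

$$
(k+1)\,t_l^k\,v_{l,k},\qquad\text{where }v_{l,k}=\frac{1}{(1-t)n}\sum_{i\notin J}\sum_{|U|=k}E_Sc_{i,U}^2 . \tag{8}
$$

Parseval's identity gives $\sum_kv_{l,k}\le V_l$. By the triangle inequality, Cauchy–Schwarz and (3), the part of $F$ of degree $k+1$ has variance at most

$$
(k+1)\Big(\sum_lw_l^*\sqrt{t_l^kv_{l,k}}\Big)^2\le(k+1)\Big(\sum_l\nu_l^*t_l^k\Big)\sum_l\frac{w_l^{*2}v_{l,k}}{\nu_l^*}\le\sum_l\frac{w_l^{*2}v_{l,k}}{\nu_l^*}.
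$$

There is no constant term. Summing over $k$ gives

$$
E[F^2\mid T_J]\le\sigma_*^2 . \tag{9}
$$

**(ii) Normality of $F$.** By (8), the terms of $F_l$ of degree above $k_0$ have variance at most $C\sup_{k\ge k_0}(k+1)(1-1/K)^k$. This tends to zero as $k_0\to\infty$, uniformly in $n$. So it suffices to check the hypotheses of Lemma 4 for each $F_l$, since they pass to convex combinations. The linear coefficients are $O(n^{-1/4})$ by Lemma 1.

To bound (7), fix $S$ as well and put $F_S=n^{-1/2}\sum_{i\notin J}z_i\rho_i$. Partition $J^c$ into $I$ and $I'$. Let $G$ and $G'$ be homogeneous multilinear polynomials in $(z_i)_{i\in I}$ and $(z_i)_{i\in I'}$, of degrees $k_1$ and $k_2$, with second moments at most one. Since $\rho_i$ does not depend on $z_i$,

$$
E[F_SGG']=E[\langle\rho,u\rangle G']+E[\langle\rho,u'\rangle G],\qquad u=\sqrt n\,\nabla G,\quad u'=\sqrt n\,\nabla G'.
$$

Here $u$ is a function of $T_I$ with $E\|u\|^2\le k_1$. Given $T_I$, the polynomial $G'$ has mean zero, and Efron–Stein gives

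$$
\operatorname{Var}(\langle\rho,u\rangle\mid T_I)\le C\|u\|^2E[\Lambda\mid T_I].
$$

Apply Cauchy–Schwarz first conditionally and then over $T_I$, and treat the second term in the same way. This gives

$$
|E[F_SGG']|\le C\sqrt{k_1+k_2}\ E[\Lambda\mid S,T_J]^{1/2}.
$$

Since $F_l=E_SF_S/(1-t)$, the same bound holds for $F_l$, with $E[\Lambda\mid T_J]$ on the right.

Now let $(g_U)$ and $(g'_{U'})$ be Euclidean unit vectors indexed by sets of sizes $k_1$ and $k_2$. Take $G=\sum_{U\subset I}g_Uz_U$ and $G'=\sum_{U'\subset I'}g'_{U'}z_{U'}$. If $d_W$ are the coefficients of $F_l$, the average of $E[F_lGG']$ over a uniformly random partition is

$$
2^{-k_1-k_2}\sum_{U\cap U'=\emptyset}g_Ug'_{U'}d_{U\cup U'} .
$$

The norm of (7) is therefore at most $C2^{k_1+k_2}\sqrt{k_1+k_2}\,E[\Lambda\mid T_J]^{1/2}$. This tends to zero in probability by Lemma 2. By Lemma 4, the distance between the conditional law of $F$ and $N(0,E[F^2\mid T_J])$ tends to zero in probability.

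**(iii) The estimated weights.** Let $\Delta=\max_l|\hat V_l-V_l|$, which tends to zero in $L^1$. Replacing $\hat V$ by $V$ changes the objective in (4) by at most $K^2\Delta$. The objective is a jointly convex function plus $\sum_lw_l^2/K$. Hence

$$
|\hat\sigma^2-\sigma_*^2|\le K^2\Delta,\qquad\sum_l(\hat w_l-w_l^*)^2\le2K^3\Delta .
$$

The variables $F_l^2$ are uniformly integrable: their terms of high degree are uniformly small in $L^2$, and the rest is bounded in $L^4$ by hypercontractivity. With Lemma 3, this shows that $\sqrt n(\widehat{ATE}-ATE)-F\to0$ in $L^2$. The theorem follows from (ii) and (9), with $\varsigma_n^2=E[F^2\mid T_J]/\sigma_*^2$. ∎

### A.3 Proof of Theorem 2

Clipping does not increase $|a_i-\hat a_i|$ when $|a_i|\le M$. When $|a_i|>M$, the clipped error is at most $2|a_i|$. So clipping adds at most $C/M^2$ to the mean squared error.

Apply Lemma 1 with $(\xi_0,\xi_1)=(0,1)$, then Jensen's inequality and Lemma 3:

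$$
E\hat V_l\le\frac1n\sum_iE\Big[\frac{(a_i-\hat a_i)^2}{p_A}+\frac{(b_i-\hat b_i)^2}{p_B}\ \Big|\ i\notin S\Big]+o(1).
$$

Now average over the kept set of Section A.1. Given that $i$ is kept and lies outside $S$, every other individual enters the subsample independently with probability $(1-\varepsilon)t_l\theta=t_l'$. Thus $\limsup_nE\hat V_l\le R(t_l')$. Taking $(\xi_0,\xi_1)=(\bar a,0)$ and $(\bar b,0)$ instead gives $E\hat V_l\le\sigma^2_{\rm unadj}+o(1)$.

For any nonrandom feasible $(w,\nu)$,

$$
E\hat\sigma^2\le\sum_l\frac{w_l^2\,E\hat V_l}{\nu_l}+\frac1K . \tag{10}
$$

If a nonnegative vector $\nu'$ satisfies the moment constraints in (3), then $\nu_l=(1-1/K)\nu_l'+K^{-2}$ defines an element of $\mathcal N$. Taking $w=\nu'=(1,0,\dots,0)$ proves the second claim.

For the first claim, define for continuous $g$ on $[0,1]$

$$
\mathsf p(g)=\inf\Big\{\int_0^1P:\ P\ge g,\ P\text{ a polynomial with nonnegative coefficients}\Big\}.
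$$

This functional is sublinear. By the Hahn–Banach theorem, some linear functional dominated by $\mathsf p$ agrees with it at $1/R$. That functional is positive, because $\mathsf p(g)=0$ for $g\le0$. It is therefore a measure $\mu$, and

$$
\int\frac{d\mu}{R}=\frac1{\mathcal V(R)},\qquad\int t^k\,d\mu\le\frac1{k+1}\quad(k\ge0).
$$

In particular, $\mu$ has no atom at $1$. Let $\mu_K$ be its image under $t\mapsto\max(1,\lfloor Kt\rfloor)/K$. For $k\ge1$,

$$
\int t^k\,d\mu_K\le\frac1{k+1}+K^{-k}\le\frac{1+2/K}{k+1}.
$$

So we may take $\nu'=\mu_K/(1+2/K)$. With $w_l\propto\nu_l/R(t_l')$, (10) gives

$$
\limsup_nE\hat\sigma^2\le\Big(\sum_l\frac{\nu_l}{R(t_l')}\Big)^{-1}+\frac1K .
$$

By uniform continuity of $1/R$, the right side tends to $\mathcal V(R)$ as $K\to\infty$. ∎

### A.4 Proof of Corollary 1

Every polynomial $P$ in (1) is convex on $[0,1]$, so $\int P\ge P(1/2)\ge1/R(1/2)$. Also $\int P\ge\int1/R$. If $1/R$ is concave and nondecreasing, a supporting line at $1/2$ has nonnegative coefficients and integral $1/R(1/2)$. If $1/R$ is a power series with nonnegative coefficients, truncate it and add the sum of the omitted coefficients as a constant. ∎

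### A.5 Proof of Theorem 3

Choose $P(t)=\sum_k\beta_kt^k$ with all $\beta_k\ge0$, such that $P>1/R$ on $[0,1]$ and $\sigma_P^2:=1/\int_0^1P>v$. Then $\beta_0>0$. We construct a random population on which an algorithm has learning curve close to $1/P$, while the information about the treatment effect is at most $n\int P$. Constants in this proof may depend on $P$.

**The population.** Let $W$ range over all sets of individuals of size $k+1$, for each $k\ge1$ with $\beta_k>0$. Put $\lambda_W=k!\,\beta_k/n^k$. Draw independently

$$
\tau\sim N(0,n^{-1/2}),\qquad\mu_i\sim N(0,1/\beta_0),\qquad\eta_W\sim N(0,1/\lambda_W).
$$

Write $z(x)=(x-p_A)/\sqrt{p_Ap_B}$. The preliminary outcome of individual $i$ in arm $x\in\{0,1\}$ is $\sqrt{p_Ap_B}\{\mu_i+\tau z(x)\}$. Every preliminary individual effect equals $\tau$.

For $i\in W$ and an assignment pattern $x\in\{0,1\}^{W\setminus i}$, define the message

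$$
g_{W,i}(x)=\mu_i\prod_{j\in W\setminus i}z(x_j)+\eta_W .
$$

Map it to $[0,1)$ by a fixed Borel bijection. Split the result into shares, one for each $j\in W\setminus i$, that are uniform subject to summing to it modulo one. Use fresh randomness for each message. Attach the share of $j$ to the potential outcome of $j$ in arm $x_j$. Any proper subset of the shares of a message consists of independent uniform variables, independent of the message.

Each potential outcome now carries a vector of shares in some cube $[0,1)^d$. On each interval $I=[h/n,(h+1)/n)$, $h\in\mathbb Z$, fix a Borel bijection $I\times[0,1)^d\to I$. Use it to encode the preliminary outcome and its shares as one real number. These numbers are the $a_i$ and $b_i$. Encoding moves each outcome by at most $1/n$, so $|ATE-\tau|\le2/n$. For large $L$, Condition 2 holds with probability tending to one.

**The algorithm.** If $W\setminus i$ lies in the training sample, then $g_{W,i}(T_{W\setminus i})$ can be decoded from the observed outcomes. Put $\zeta_j=z_j$ for $j$ in the training sample and $\zeta_j=0$ otherwise, and write $\zeta_U=\prod_{j\in U}\zeta_j$. The algorithm returns $\hat a_i=\hat b_i=\sqrt{p_Ap_B}\,\hat\mu_i$, where

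$$
\hat\mu_i=\frac1{P(t)}\sum_{W\ni i}\lambda_W\,\zeta_{W\setminus i}\,g_{W,i}(T_{W\setminus i}).
$$

In Definition 2, the $\zeta_j$ are independent and bounded, with mean $0$ and variance $t$. We have

$$
P(t)(\mu_i-\hat\mu_i)=\beta_0\mu_i-\sum_{W\ni i}\lambda_W\zeta_{W\setminus i}\eta_W+\mu_i\Big\{P(t)-\beta_0-\sum_{W\ni i}\lambda_W\zeta_{W\setminus i}^2\Big\}.
$$

The expression in braces has mean $O(1/n)$, and changing one $\zeta_j$ changes it by $O(1/n)$. By Efron–Stein, its second moment is $O(1/n)$, uniformly in $t$.

The other terms are orthogonal under the randomness of the training sample. Their total second moment, averaged over $i$, is

$$
\frac{\beta_0^2}n\sum_i\mu_i^2+\sum_{k\ge1}t^k\,\frac{k+1}n\sum_{|W|=k+1}\lambda_W^2\eta_W^2 .
$$

By the law of large numbers, the coefficient of $t^k$ converges in probability to $\beta_k$. Since also $\tau\to0$ in probability, $\sup_t|R_n(t)-1/P(t)|\to0$ in probability. The population therefore belongs to $\mathcal P_n$ with probability tending to one.

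**The information in the experiment.** Given the assignment $T$ of the actual experiment, put

$$
y_i=\tau z_i+\mu_i,\qquad y_W=\tau z_W-\eta_W .
$$

The only messages whose shares are all observed are

$$
g_{W,i}(T_{W\setminus i})=z_{W\setminus i}\,y_i-y_W .
$$

So the data can be generated from $T$, $(y_i)$, $(y_W)$ and independent noise. The point is that the $k+1$ messages of a set $W$ help to predict $k+1$ individuals, but together they supply only one observation of $\tau$.

Given these variables, $\tau$ is normal. Since $\sum_iz_i^2=n$, its precision is

$$
\sqrt n+\beta_0n+\sum_W\lambda_Wz_W^2\le\sqrt n+\beta_0n+\sum_{k\ge1}\frac{k!\,\beta_k}{n^k}\,\frac{n^{k+1}}{(k+1)!}=\sqrt n+n\int_0^1P .
$$

Hence, averaging over the random population, every estimator satisfies

$$
E\min\{n(\widetilde{ATE}-ATE)^2,\,B\}\ge E\min\{\sigma_P^2Z^2,\,B\}-o(1)
$$

for each fixed $B$. Conditioning on membership in $\mathcal P_n$ changes the left side by $o(1)$. Letting $B\to\infty$ proves the first claim.

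The posterior probability that an interval covers $ATE$ is at most $\phi(\sqrt n|CI|)+o(1)$, where $\phi(x)=2\Phi(x/(2\sigma_P))-1$. This function is bounded, increasing and concave on $[0,\infty)$. Conditioning again on $\mathcal P_n$ and using Jensen's inequality gives

$$
1-\alpha\le\phi\big(\sqrt n\,E[\,|CI|\mid\mathcal P_n]\big)+o(1).
$$

Since $\phi(2q_\alpha\sigma_P)=1-\alpha$, the second claim follows. ∎

## Appendix B. Proofs of Lemmas

Note that $M$, $\gamma$ and $1/\kappa$ are all $n^{o(1)}$.

### B.1 Proof of Lemma 1

The bound $\|r\|\le\|a\|$ follows from $0\le\psi\le1$. Since $\psi(x)\le x/\kappa$, we can write $\psi(\Gamma)Da=\Gamma y$ with $\|y\|\le\|a\|/\kappa$. Each coordinate of $\Gamma y$ is at most $(M^2+1)\|y\|$ in absolute value. Together with $\max_i|a_i|\le Cn^{1/4}$, this bounds $\max_i|r_i|$.

Put $h=D(\xi_0\mathbf 1+\xi_1E[f\mid X])$ and $x=Q_\lambda Da$, so that $\langle Da,x\rangle=\lambda\|x\|^2+\langle x,\Gamma x\rangle$. By Jensen's inequality and Cauchy–Schwarz, $\langle h,x\rangle^2\le(\xi_0^2+\xi_1^2)\langle x,\Gamma x\rangle$. Therefore

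$$
\langle Da,x\rangle=\langle Da-h,x\rangle+\langle h,x\rangle\le\Big(\frac{\|Da-h\|^2}\lambda+\xi_0^2+\xi_1^2\Big)^{1/2}\langle Da,x\rangle^{1/2}.
$$

It follows that

$$
\|\lambda x\|^2\le\lambda\langle Da,x\rangle\le\|Da-h\|^2+\lambda(\xi_0^2+\xi_1^2).
$$

By (5), $r$ is the average of $\lambda x$ under the probability measure $d\lambda/(\gamma\lambda)$ on $[\kappa,1]$. Jensen's inequality completes the proof. ∎

### B.2 Proof of Lemma 2

Let $X^{-j}$ be $X$ with its $j$th coordinate replaced by $*$. Define $\Gamma^{(j)}$, $Q^{(j)}_\lambda$ and $r^{(j)}$ using $\Sigma(X^{-j})$ in place of $\Sigma(X)$, with the same $D$. Then $r^{(j)}$ does not depend on $T_j$.

Generate the subsample by erasing the coordinates of $X$ with $s_j=0$, where $s_1,\dots,s_n$ are independent Bernoulli$(\theta)$. Then $\Sigma(X^{-j})=E[f\otimes f\mid X,s_j=0]$, so

$$
\Delta_j:=\Sigma(X)-\Sigma(X^{-j})=\frac{E[(s_j-\theta)\,f\otimes f\mid X]}{1-\theta}. \tag{11}
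$$

The resolvent identity $Q_\lambda-Q^{(j)}_\lambda=-Q_\lambda D\Delta_jDQ^{(j)}_\lambda$ gives

$$
\|r-r^{(j)}\|\le C\|\Delta_j\|_F/\kappa . \tag{12}
$$

Applying the identity twice gives, for $\|u\|=1$,

$$
\Big|\langle u,r-r^{(j)}\rangle+\frac{E[(s_j-\theta)\,\Xi\mid X]}{(1-\theta)\gamma}\Big|\le\frac{C\|\Delta_j\|_F^2}{\kappa^2},\qquad \Xi=\int_\kappa^1\langle Df,Q_\lambda u\rangle\langle Df,Q_\lambda Da\rangle\,d\lambda . \tag{13}
$$

**The first-order term.** Condition on $X$. For every vector $y$, the spectral theorem and $\int_0^\infty x(x+\lambda)^{-2}d\lambda\le1$ give

$$
\int_\kappa^1E\langle Df,Q_\lambda y\rangle^2d\lambda\le\int_\kappa^1\langle y,Q_\lambda\Gamma Q_\lambda y\rangle\,d\lambda\le\|y\|^2 .
$$

Hence $E|\Xi|\le\|a\|$. This bound does not grow with the range of penalties, which is the reason for averaging over them. We also have $|\Xi|\le M^2\|a\|/\kappa$.

Let $\zeta=\sum_jx_j(s_j-\theta)$ with $\sum_jx_j^2=1$. Then $E\zeta^2\le1/4$, and Hoeffding's inequality gives $\Pr(|\zeta|>\sqrt\gamma)\le2\kappa^2$. So $E[|\zeta|;|\zeta|>\sqrt\gamma]\le\kappa$, and

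$$
|E\,\Xi\zeta|\le\sqrt\gamma\,\|a\|+M^2\|a\|=2\sqrt\gamma\,\|a\| .
$$

Taking the supremum over $x$ gives $\sum_j\{E(s_j-\theta)\Xi\}^2\le4\gamma\|a\|^2$. By (13), for every set $J$,

$$
\sup_{\|u\|=1}\sum_{j\notin J}\langle u,r-r^{(j)}\rangle^2\le\frac C\gamma+\frac C{\kappa^4}\sum_{j\notin J}\|\Delta_j\|_F^4 . \tag{14}
$$

**The choice of $J$.** Draw the subsample in two stages, each retaining a coordinate with probability $\sqrt\theta$. Let $X'$ be the result of the first stage. Put $\Sigma'(X')=E[f\otimes f\mid X']$ and $\Delta_j'=\Sigma'(X')-\Sigma'(X'^{-j})$. Then $\Delta_j=E[\Delta'_j\mid X]$. Identity (11) for the second stage, together with Bessel's inequality, gives

$$
\sum_j\|\Delta'_j\|_F^2\le CM^4=C\gamma .
$$

Let $J=\{j:E\|\Delta'_j\|_F^2>n^{-1/8}\}$. Then $|J|\le C\gamma n^{1/8}$.

On one coordinate, the map $g\mapsto E[g(X'_j)\mid X_j]=\sqrt\theta\,g(X_j)+(1-\sqrt\theta)g(*)$ preserves means. Its output has variance

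$$
\theta\operatorname{Var}g(X_j)\le\sqrt\theta\operatorname{Var}g(X'_j).
$$

The map is therefore an $L^2$ contraction followed by $\mathsf T_\varrho$, with $\varrho=\theta^{1/4}$. The same is true of its tensor power.

The atoms of $X_j$ have mass at least $p_0/K$, and $\varrho$ is bounded away from one. Hypercontractivity thus provides $m\in(2,4]$, depending only on $K$ and $p_0$, such that

$$
\|E[g(X')\mid X]\|_{L^m}\le\|g(X')\|_{L^2}\quad\text{for all }g .
$$

Take $g=\|\Delta_j'\|_F$. Since $\|\Delta_j\|_F\le2M^2$,

$$
\sum_{j\notin J}E\|\Delta_j\|_F^4\le(2M^2)^{4-m}\sum_{j\notin J}\big(E\|\Delta_j'\|_F^2\big)^{m/2}\le C\gamma^2n^{-(m-2)/16}=o(\kappa^4).
$$

Together with (12) and (14), this proves (6). ∎

### B.3 Proof of Lemma 3

Consider one split, and put $e=Da-\tilde a$. Then

$$
r-e=\psi(\hat\Gamma)(\check a-Da)+\{\psi(\hat\Gamma)-\psi(\Gamma)\}Da .
$$

Given $X$ and $f_1,\dots,f_n$, the coordinates of $\check a-Da$ are independent and centered, with variances at most $C\sqrt n$. Also $\operatorname{tr}\psi(\hat\Gamma)^2\le\operatorname{tr}\hat\Gamma/\kappa\le(M^2+1)/\kappa$. So the first term has expected squared norm at most $Cn^{-1/2}(M^2+1)/\kappa$.

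By the resolvent identity, the second term has norm at most $C\|\hat\Gamma-\Gamma\|_F/\kappa$, and $E\|\hat\Gamma-\Gamma\|_F^2\le M^4/n$. Hence

$$
E\|e-r\|^2\to0 . \tag{15}
$$

**The estimate.** Define $\tilde\rho$ like $\rho$, with $e^a,e^b$ in place of $r^a,r^b$. The error of the first quantity in (2), multiplied by $\sqrt n$, is

$$
\frac1{\sqrt n}\sum_i(\omega_i-1)(a_i-b_i)+\frac1{\sqrt n}\sum_i\omega_iz_i\rho_i+\frac1{\sqrt n}\sum_i\omega_iz_i(\tilde\rho_i-\rho_i).
$$

Given the split, the assignments in $H_2$ are independent of $\rho$ and $\tilde\rho$. The last sum therefore tends to zero in $L^2$ by (15), and the first two have bounded second moments.

Given $T$, the $n$ splits are independent and identically distributed. So the average of the first two sums is within $O(n^{-1/2})$ in $L^2$ of its conditional mean given $T$. That mean is $F_l$ plus the terms with $i\in J$. By Lemma 1, these terms total at most $C|J|n^{-1/4}\to0$.

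**The variance.** By (15) and Cauchy–Schwarz, replacing $e$ by $r$ in the second quantity in (2) changes it by $o(1)$ in $L^1$. Given $X$, the result is an average of independent terms. Its conditional mean is

$$
v(X)=\frac{\|r^a\|^2/p_A+\|r^b\|^2/p_B}{1-t},
$$

and its conditional variance is $O(n^{-1/2})$ by Lemma 1.

For either arm, $\|r\|^2-\|r^{(j)}\|^2=2\langle r,r-r^{(j)}\rangle-\|r-r^{(j)}\|^2$. Efron–Stein and Lemma 2 give

$$
E\operatorname{Var}(\|r\|^2\mid S,T_J)\le8\|a\|^2E\Lambda+2E\sum_{j\notin J}\|r-r^{(j)}\|^4\to0 .
$$

We may thus replace $v(X)$ by $E[v(X)\mid S,T_J]$. Given $T_J$, these variables are bounded, independent across splits, and have mean $V_l$. Their average is within $O(n^{-1/2})$ of $V_l$ in $L^2$. ∎

### B.4 Proof of Lemma 4

We use three published results.

1. The invariance principle [24] concerns multilinear polynomials of bounded degree and variance, in independent standardized variables with bounded third absolute moments. If the largest influence $\max_i\sum_{W\ni i}d_W^2$ tends to zero, then replacing the variables by standard normals changes the law by $o(1)$ in bounded Lipschitz distance.
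2. A sequence in a fixed Wiener chaos of order at least two, with convergent variance, is asymptotically normal if all nontrivial contractions of its kernel tend to zero in norm [22].
3. Asymptotically normal sequences in chaoses of distinct fixed orders are jointly asymptotically normal and independent [23].

In degree $k\ge2$, the influence of $i$ is the squared norm of a row of (7) with $(k_1,k_2)=(1,k-1)$. It therefore tends to zero uniformly in $i$. In degree one this holds by assumption. By the first result, we may take the variables to be standard normal.

Pass to a subsequence along which the variance of each homogeneous part converges. Up to constants depending on the degree, the contraction norms are $\|B^TB\|_F$ for the matrices $B$ in (7). These satisfy $\|B^TB\|_F\le\|B\|_{\rm op}\|B\|_F\to0$. The second and third results give the conclusion along this subsequence. Every subsequence has such a further subsequence, so the lemma follows. ∎
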